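\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb E}
\newcommand{\Av}{\mathbb A}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bu}{\mathbf u}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\ind}[1]{\mathbf 1_{#1}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\eps}{\varepsilon}

\title[Three points, bounded error and long gaps]
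{Limit points of prime gaps:\\ three points, bounded error and long gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d_n$ be the $n$th gap between primes and let
$R_*(T)=\log T(\log_2T)^2\log_4T/(\log_3T)^2$. Let $f$ be any unbounded
nondecreasing function with $f=o(R_*)$. We show unconditionally that among
any three real numbers there are two whose difference $\alpha$ satisfies
$d_n=\alpha f(p_n)+O(1)$ infinitely often. Hence the limit points of
$(d_n/f(p_n))$ fill at least half of every interval $[0,X]$, and
asymptotically at least two thirds. Baker and Freiberg required five
numbers, allowed an error $o(f(p_n))$, and treated smaller and more regular
$f$. The proof joins the recent anti-sieve for long gaps to a signed sieve
weight of level $5/8$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Write $p_n$ for the $n$th prime and $d_n=p_{n+1}-p_n$. For a positive
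function $f$, let $\cL[f]$ be the set of limit points in $[0,\infty]$ of
$(d_n/f(p_n))$. The prime number theorem makes $f=\log$ the natural choice,
and Erd\H os conjectured that $\cL[\log]=[0,\infty]$. The only elements of
this set known individually are $0$ and $\infty$. Much more is known about
differences. Say that $f$ has the \emph{$m$-point property} if, among any
$m$ real numbers, some two differ by an element of $\cL[f]$.

Banks, Freiberg and Maynard \cite{BFM} proved the nine-point property for
$f=\log$, and Pintz \cite{Pin} reduced nine to five. Baker and Freiberg
\cite{BF} brought in the long gaps of Ford, Green, Konyagin, Maynard and
Tao \cite{FGKMT}. They obtained the five-point property for all
sufficiently regular $f$ with
\[
 f(T)=o(\log T\log_2T\log_4T/\log_3T).
\]
It follows that $\cL[f]\cap[0,X]$ has measure at least $3X/25$, and at
least $(1/4-o(1))X$. Under a variant of the Elliott--Halberstam conjecture
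they reached three points.

Merikoski \cite{Mer} later used Chen's sieve to get four points and measure
$X/3$ for $f=\log$, and remarked that the normalizations of \cite{BF} could
also be treated. Very recently Lau \cite{Lau} proved that the
Elliott--Halberstam conjecture implies $\cL[\log]=[0,\infty]$. His
introduction records, for $f=\log$, the asymptotic proportion $25/74$ from a
formalization maintained by Lin, and a conditional proportion $2/3$ due to
Benatar. Meanwhile OpenAI \cite{OAI} showed that $d_n\gg R_*(p_n)$
infinitely often, where
\[
 R_*(T)=\frac{\log T\,(\log_2T)^2\log_4T}{(\log_3T)^2}.
\]

We strengthen the theorem of Baker and Freiberg in three respects. First,
three points suffice, with no hypothesis. Second, $f$ may be any unbounded
nondecreasing function that is $o(R_*)$. Third, the error $o(f(p_n))$
implicit in the notion of a limit point becomes an absolute constant. Let
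$\lambda$ denote Lebesgue measure.

\begin{theorem}\label{thm:limit}
There is an absolute constant $C$ with the following property. Let $f$ be
positive, nondecreasing and unbounded, with $f(T)=o(R_*(T))$. For any real
$\alpha_1\le\alpha_2\le\alpha_3$ there are $i<j$ such that
\[
 |d_n-(\alpha_j-\alpha_i)f(p_n)|\le C
\]
for infinitely many $n$. In particular $f$ has the three-point property,
and
\begin{align}
 \lambda([0,X]\cap\cL[f])&\ge X/2 &&(X\ge0),\label{eq:half}\\
 \lambda([0,X]\cap\cL[f])&\ge(2/3-o(1))X &&(X\to\infty).\label{eq:twothirds}
\end{align}
\end{theorem}

This comes from a statement that involves no normalization and holds in
every short interval.

\begin{theorem}\label{thm:finite}
There are absolute constants $c,C>0$ such that the following holds for all
large $N$. If $s,t\ge0$ and $s+t\le cR_*(N)$, then $[N,N+N^{1-c}]$ contains
two consecutive primes whose difference is within $C$ of one of $s$, $t$
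and $s+t$.
\end{theorem}

Both results follow from our main result, Theorem~\ref{thm:general}. That
theorem also shows that at least half of the even numbers up to $cR_*(N)$,
suitably weighted, occur exactly as gaps in each such interval
(Theorem~\ref{thm:exact}).

We do not prove Erd\H os's conjecture, and we identify no new individual
limit point. The three-point property alone cannot give more than
\eqref{eq:half} and \eqref{eq:twothirds}, as the complements of $(1,2)$ and
of $(\frac13,\frac23)+\ZZ$ show. To enlarge the order of the range in
Theorem~\ref{thm:finite}, one would have to improve \cite{OAI}.

\section{Notation and terminology}\label{sec:notation}

\begin{itemize}[label=---,leftmargin=2em]
\item The letter $p$ denotes a prime, $\log_j$ is the $j$-fold logarithm,
 $e(t)=e^{2\pi it}$, $t_+=\max(t,0)$ and $\Phi^-=(-\Phi)_+$.
\item The parameter $N$ tends to infinity. We put $L=\log N$,
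 $z=\exp(L^{1/3})$ and $y=cR_*(N)$, where $c>0$ is a small constant.
\item A finite set of integers is \emph{admissible} if it misses a residue
 class modulo every prime.
\item One prime $p_0$ is set aside; it is chosen in \S\ref{sec:MT}. We
 write $P$ for the product of the primes $p\le z$ other than $p_0$.
\item For a periodic function $w$ on $\ZZ$, $\EE w$ is its mean over a
 period.
\item We say that $w$ has \emph{level} $Q$ if it is a linear combination of
 functions $e(an/q)$ with $q\le Q$ squarefree and $p_0\nmid q$. If also
 $w\ge0$, each Fourier coefficient has modulus at most $\EE w$. Then
 $w\le Q^2\EE w$, and $w$ is a combination of indicators of residue classes
 to moduli at most $Q$, with coefficients of total modulus at most
 $Q^3\EE w$.
\item Other symbols introduced inside \S\S\ref{sec:cover}--\ref{sec:signed}
 are local to their section unless quoted later.
\end{itemize}

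\section{Proof strategy}\label{sec:outline}

As in \cite{BFM}, we take an admissible set
$\cH=\cH_1\cup\cH_2\cup\cH_3\subseteq[1,y]$. We seek $n$ such that all
primes in $n+[1,y]$ lie in $n+\cH$, and two of the sets $n+\cH_i$ contain
primes.

In \cite{BF} the first requirement is met by fixing one residue class. In
\S\ref{sec:cover} we replace that class by a nonnegative weight of small
level. This uses the anti-sieve of \cite{OAI} (see also \cite{Rad,Sha}),
modified so that it spares $\cH$.

For the second requirement, we multiply by a Maynard--Tao weight
\cite{May}, so that $n+\cH_i$ contains many primes on average. It then
suffices to show that $n+\cH_i$ contains a prime with probability greater
than $1/3$. Suppose that $\psi$ is a divisor sum equal to $1$ at the
primes. Let $\cM(\psi)$ and $\cM(\psi^-)$ be the masses of $\psi$ and
$\psi^-$, relative to that of the primes. If $\sum_{h\in\cH_i}\psi(n+h)$
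has small variance, the probability in question is essentially at least
\[
 (1-\cM(\psi^-))/\cM(\psi).
\]
Paying for the negative part in this way is akin to Chen's switching, used
in \cite{Mer}. Variances of sieve weights in very short intervals go back
to Friedlander; see \cite{Mat}.

The variance involves no primes, only correlations of two divisor sums. In
\S\ref{sec:corr} we evaluate these for divisors $ab$ with
$a\le N^{1/2-\eps}$ and $b\le N^{1/8-\eps}$, using a theorem of Grimmelt
and Merikoski \cite{GM}. The exponent $5/8$ is familiar from applications
of Watt's mean value theorem \cite{Watt} and from the work of Pascadi
\cite{Pas}. The linear sieve at this level gives only $5/16$. We take
instead a product of two truncated von Mangoldt sums, of lengths $n^{1/2}$
and $n^{1/8}$. The first vanishes at squarefree composites with an odd
number of prime factors, and the second damps numbers with small prime
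factors. In \S\ref{sec:signed} we show that $\cM(\psi)=2$ and, narrowly,
that $\cM(\psi^-)<1/3$.

\section{A modification of Erd\H os--Rankin and of the anti-sieve}
\label{sec:cover}

\subsection{Main result}

\begin{proposition}\label{prop:cover}
Fix $k\ge1$ and $\eta\in(0,1)$. Let $c=c(k,\eta)$ be small and $N$ large.
For every prime $p_0$ and every admissible $\cH\subseteq[1,y]$ of size $k$,
there is a function $w_0\ge0$ of period $P$ and level $N^\eta$ such that
\[
 \EE w_0=1,\qquad \EE(w_0\ind{\mathcal E})\le z^{-10}.
\]
Here $\mathcal E$ is the set of $n$ for which
$\{h\in[1,y]\cap\ZZ:(n+h,P)=1\}\ne\cH$.
\end{proposition}

Put $x=\eta L/4$ and $W=\prod_{p\le x,\,p\ne p_0}p$. Then $W\le N^{\eta/2}$
and $y\le x\log^2x$.

\begin{lemma}\label{lem:ER}
There is an integer $b$ such that the $h\in[1,y]$ with $(b+h,W)=1$ form a
disjoint union $\cH\cup\cS$ with $\#\cS\ll_k cL$.
\end{lemma}

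\begin{proof}
For each $p\mid W$ we remove a class $-b\bmod p$ that misses $\cH$. Let
$v=x^{\log_3x/(4\log_2x)}$. If $p>v$ and $p$ divides no element of $\cH$,
remove the class $0$. For the other $p$, choose among the classes missing
$\cH$ uniformly and independently. An integer $m\in[1,y]\setminus\cH$
escapes the random classes with probability $O(g(m)/\log v)$, where
\[
 g(m)=\prod_{h\in\cH}\frac{|m-h|}{\varphi(|m-h|)}\ll_k(\log_2x)^k.
\]

If $m$ escapes the zero classes, then it is $v$-smooth, or it is divisible
by one of $O_k(\log x)$ omitted primes exceeding $v$, or $m=lp$ with $p>x$
and $l\le\log^2x$. By the standard bound for smooth numbers, the first two
cases cover $O_k(y/\log^3x)$ integers. For the third, note that
\[
 g(m)\le\sum_{h\in\cH}\Big(\frac{|m-h|}{\varphi(|m-h|)}\Big)^k
 \ll_k\sum_{h\in\cH}\ \sum_{d\mid m-h,\ d\le\sqrt x}d^{-1/2}.
\]
By the Brun--Titchmarsh inequality, the number of such $m$ with
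$d\mid m-h$ is
\[
 \ll\sum_{l\le\log^2x}\frac{y\,(d,l)}{l\,\varphi(d)\log x}
 \ll\frac{\tau(d)}{\varphi(d)}\cdot\frac{y\log_2x}{\log x}.
\]
The sum over $d$ converges. So the expected size of $\cS$ is
$\ll_k y\log_2x/(\log x\log v)\ll cL$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cover}}

Let $\cQ$ be the set of primes $p\mid P$ with $p>y^3$. For $p\mid P/W$, let
$\xi_{p,0}$ indicate that $p\mid\prod_{h\in\cH}(n+h)$. For $p\in\cQ$ and
$s\in\cS$, let $\xi_{p,s}$ indicate that $p\mid n+s$. For each $p$, at most
one of these variables equals $1$. Let $\theta_{p,s}$ be the probability
that $\xi_{p,s}=1$, divided by the probability that all the variables
attached to $p$ vanish. Thus $\theta_{p,0}\ll_k1/p$, and for $s\in\cS$ we
have $\theta_{p,s}=\theta_p:=1/(p-k-\#\cS)$.

Let $\EE'$ refer to the model in which all the $\xi_{p,s}$ are independent,
with odds $\theta_{p,s}$. The true law is this model conditioned on the
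event $D$ that at most one variable per prime equals $1$. In the model, the
variables $e_{p,s}=\theta_{p,s}-(1+\theta_{p,s})\xi_{p,s}$ have mean $0$
and variance $\theta_{p,s}$. Extend $e_{p,s}$ and $\theta_p$
multiplicatively to squarefree $r$.

With $r$ running over products of distinct primes of $\cQ$, put, following
\cite{OAI},
\[
 B=\sum_{r>1}\frac{\theta_r}{\log r},\qquad a(1)=1,\qquad
 a(r)=-\frac1{B\log r}\quad(r>1).
\]
We have $B=\int_0^\infty(\prod_{p\in\cQ}(1+\theta_pp^{-t})-1)\,dt$, and the
product is $\gg1/(t\log y)$ for $1/\log z\le t\le1/\log y$. Hence
$B\gg\log(\log z/\log y)/\log y\gg1$. Define
\[
 A_0=\prod_{p\mid P/W}(1+e_{p,0}),\qquad
 A_s=\sum_ra(r)e_{r,s}\quad(s\in\cS),\qquad A=A_0\prod_{s\in\cS}A_s.
\]
Then $A_0=0$ if some $\xi_{p,0}=1$, and $A_s=0$ if $\xi_{p,s}=0$ for all
$p\in\cQ$. So $A(n)=0$ whenever $n\equiv b\pmod W$ and $n\in\mathcal E$.

Expand $A$ in the orthogonal monomials $\prod_{s\in\cS\cup\{0\}}e_{r_s,s}$,
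and let $A^\flat$ be the part with $\prod_sr_s\le N^{\eta/4}$. Put
$\sigma=1/\log z$. Since
$r^\sigma-1\le\sigma\log r+(\sigma\log r)^2r^\sigma$,
\[
 \sum_ra(r)^2\theta_r(r^\sigma-1)
 \le\frac\sigma B+\frac{\sigma^2}{B^2}\prod_{p\in\cQ}(1+\theta_pp^\sigma)
 \ll\sigma.
\]
Also $\EE'A_s^2\ge1$ and
$\prod_p(1+\theta_{p,0}p^\sigma)\ll_k\EE'A_0^2$. For small $c$, Rankin's
trick therefore gives
\begin{equation}\label{eq:rankin}
 \frac{\EE'(A-A^\flat)^2}{\EE'A^2}
 \ll_kN^{-\eta\sigma/4}(1+O(\sigma))^{\#\cS}\le\exp(-\eta L^{2/3}/8).
\end{equation}

For $s\in\cS$ and $p\in\cQ$, the bound $|a(pr)|\le|a(r)|$ gives
\[
 \EE'(A_s^2\xi_{p,s})\le\theta_p\sum_{p\nmid r}(a(r)-a(pr))^2\theta_r
 \le4\theta_p\EE'A_s^2.
\]
Hence the complement of $D$ carries a proportion
$O((\#\cS)^2\sum_{p\in\cQ}p^{-2})=o(1)$ of $\EE'A^2$. With
\eqref{eq:rankin}, this shows that
$\EE'((A^\flat)^2\ind D)\sim\EE'A^2$.

Let $w_0$ be $\ind{n\equiv b\,(W)}A^\flat(n)^2$, scaled to have mean $1$.
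It has level $WN^{\eta/2}\le N^\eta$. Where $A=0$ we have
$(A^\flat)^2=(A-A^\flat)^2$, so \eqref{eq:rankin} gives the bound for
$\EE(w_0\ind{\mathcal E})$.\qed

\section{A correlation estimate for divisor sums}\label{sec:corr}

\subsection{Main result}

\begin{proposition}\label{prop:corr}
For each $\eps\in(0,1/8)$ there is $\delta>0$ with the following property.
Let $\xi$ and $\xi'$ each have the form
\begin{equation}\label{eq:bilinear}
 n\mapsto\sum_{\substack{ab\mid n\\ a\le N^{1/2-\eps},\ b\le N^{1/8-\eps}}}
 \alpha_a\beta_b,\qquad|\alpha_a|,|\beta_b|\le1.
\end{equation}
If $1\le q,|h|\le N^\delta$, $n_0\in\ZZ$ and $I\subseteq[N,3N]$ is an
interval, then
\[
 \sum_{\substack{n\in I\\ n\equiv n_0\,(q)}}\xi(n)\xi'(n+h)
 =|I|\,\EE\big(\ind{n\equiv n_0\,(q)}\xi(n)\xi'(n+h)\big)
 +O_\eps(N^{1-\delta}).
\]
\end{proposition}

For $g\in\SL(\mathbb R)$ and $\rho>0$, put
$\|g\|_\rho=\max(|g_{11}|,|g_{12}|/\rho,\rho|g_{21}|,|g_{22}|)$. Normalize
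Haar measure so that $\SL(\ZZ)$ has covolume $1$. The next lemma is
\cite[Theorem 1.1]{GM} for two point masses and the trivial character, with
the Kim--Sarnak exponent $7/64$.

\begin{lemma}\label{lem:GM}
Let $\Gamma$ be a congruence subgroup containing $-1$, and let
$\gamma_0\in\SL(\ZZ)$. Let $F(g)=F_0(g_{11},g_{21},g_{22})$, where $F_0$ is
smooth and supported on $\prod_{i\le3}[Y_i,2Y_i]$, and
$|\partial^{\mathbf j}F_0|\le\prod_i(Z/Y_i)^{j_i}$ for $|\mathbf j|\le10$.
Suppose that $X,Z\ge1$ and $Y=Y_1Y_3>1$. Then
\begin{multline*}
 \sum_{\gamma\in\gamma_0\Gamma}F(\gamma)
 -\frac1{[\SL(\ZZ):\Gamma]}\int F\\
 \ll Z^{O(1)}Y^{1/2+o(1)}\Big(1+\frac Y{X^2}\Big)^{7/64}
 \cK\Big(\gamma_0\Gamma\gamma_0^{-1},\frac{Y_1}{Y_2}\Big)^{1/2}
 \cK\Big(\Gamma,\frac{Y_3}{Y_2}\Big)^{1/2},
\end{multline*}
where $\cK(\Gamma,\rho)$ is the sum of $1/\|\sigma\|_\rho$ over
$\sigma\in\Gamma$ with $\|\sigma\|_\rho\le3X$.
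\end{lemma}

\subsection{Proof of Proposition \ref{prop:corr}}

Take $\delta$ small in terms of $\eps$, and let $\lesssim$ hide a factor
$N^{O(\delta)}$. Put $B=N^{1/8-\eps}$.

\emph{Dispersion.} At a cost $N^{1-2\delta+o(1)}$, replace $\ind I$ by a
smooth $\omega$ supported in $[N/2,4N]$ with
$\omega^{(j)}\ll_jN^{(2\delta-1)j}$. Write $n=a_2u_1$ and $n+h=a_1u_2$,
where $a_2$ and $a_1$ are the variables $a$ in $\xi$ and $\xi'$. The number
$(a_1,a_2)$ divides $h$. Dividing $n,h,a_1,a_2$ by it gives a sum of the
same shape, with $N$ changed by a factor $\lesssim1$. So we treat
$(a_1,a_2)=1$, with $a_i\asymp A_i$. Put
\[
 J=N/(A_1A_2)\gtrsim N^{2\eps}.
\]

Given $\ba=(a_1,a_2)$, the solutions $\bu$ of $a_1u_2-a_2u_1=h$ form a
progression with difference $\ba$. For $\bb=(b_1,b_2)\in[1,B]^2$, let
$\chi_\bb(\ba,\bu)$ indicate that
\[
 b_1\mid u_1,\qquad b_2\mid u_2,\qquad a_2u_1\equiv n_0\pmod q.
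\]
Let $\bar\chi_\bb(\ba)$ be its mean along the progression, and put
\[
 G=\sum_\bb\beta_{b_1}\beta'_{b_2}(\chi_\bb-\bar\chi_\bb),\qquad
 T(\ba)=\sum_\bu\omega(a_2u_1)G(\ba,\bu).
\]
By Poisson summation the terms $\bar\chi_\bb$ produce the stated main term.
So it suffices to prove that $\sum_\ba|T(\ba)|\lesssim N^{1-\eps}$. By
Cauchy--Schwarz, this follows from
\begin{equation}\label{eq:dispersion}
 \sum_{(a_1,a_2)=1}\Omega(\ba)|T(\ba)|^2\lesssim N+JN^{1-3\eps},
\end{equation}
where $\Omega$ is a smooth majorant of the ranges $a_i\asymp A_i$. Poisson
summation also shows that $T$ is negligible unless $J\lesssim B^2$, which
we now assume. As $A_i^2\le N$, we then have $(A_1/A_2)^{\pm1}\lesssim B^2$.

The function $k\mapsto\chi_\bb(\ba,\bu+k\ba)$ is zero or indicates one
class to a modulus $m\le qB^2$. In the latter case $b_1$ and $b_2$ divide
$mh$, so each $m$ arises from $N^{o(1)}$ pairs $\bb$. Hence the Fourier
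coefficients of $k\mapsto G(\ba,\bu+k\ba)$ satisfy
\begin{equation}\label{eq:Ghat}
 \widehat G(0)=0,\qquad\widehat G(l/d)\lesssim1/d\quad((l,d)=1),
\end{equation}
and they vanish for $d>qB^2$. Likewise $\sum_\bb\bar\chi_\bb\lesssim1$, so
$G\lesssim1$ in our ranges.

Open the square in \eqref{eq:dispersion}, with variables $\bu$ and
$\bu+k\ba$, where $|k|\ll J$. There is a unique way to write
$\bu=j\ba+h\mathbf v$ with $0\le j<|h|$, where $\ba$ and $\mathbf v$ are the
rows of some $\gamma\in\SL(\ZZ)$. We obtain
\begin{equation}\label{eq:opened}
 \sum_{j,k}\ \sum_{\gamma\in\SL(\ZZ)}F_{j,k}(\gamma)\,
 G(\ba,\bu)\overline{G(\ba,\bu+k\ba)},
\end{equation}
where $F_{j,k}=\Omega(\ba)\omega(a_2u_1)\omega(a_2u_1+ka_1a_2)$. The
\emph{expected value} of an inner sum is $\int F_{j,k}$ times the mean of
$G\overline G$ over the residue classes of $\SL(\ZZ)$.

\emph{The expected values.} In the coordinates $a_1,a_2,t=u_1/a_1$, Haar
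measure is a constant times $da_1\,da_2\,dt/|h|$, whatever $j$ is. If $j$
and the class of $\gamma$ are uniform, the law of $(\ba,\bu)$ is invariant
under $\bu\mapsto\bu+\ba$. So the expected values sum to a constant times
\[
 \int\Omega(\ba)\sum_\theta\big\langle|\widehat G(\theta)|^2\big\rangle
 \sum_ke(-k\theta)\int\omega(ta_1a_2)\,\omega((t+k)a_1a_2)\,dt\,d\ba,
\]
where $\langle\cdot\rangle$ is the mean over $j$ and the classes. The sum
over $k$ is $\lesssim J^2$, and it is negligible unless $\theta$ lies within
$\lesssim1/J$ of an integer. By \eqref{eq:Ghat}, the whole expression is
\[
 \lesssim A_1A_2\sum_{d\le qB^2}\frac1{d^2}\cdot\frac dJ\cdot J^2
 \lesssim N.
\]
The terms $k=0$ of \eqref{eq:opened}, and their expected values, are also
$\lesssim N$.

\emph{The deviations.} It remains to show that each inner sum with $k\ne0$
is within $\lesssim N^{1-3\eps}$ of its expected value. Up to $O(N^{-9})$,
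$\bar\chi_\bb(\ba)$ is the average of $\chi_\bb(\ba,\bu+l\ba)$ over
$l\le N^{10}$. Coincident shifts contribute negligibly to these averages.
So it suffices to fix distinct $l,l'\ll N^{10}$ and to bound the sum, over
$\bb$ and $\bb'$, of the absolute deviations of
\[
 \sum_\gamma F_{j,k}(\gamma)\,\chi_\bb(\ba,\ell\gamma)\,
 \chi_{\bb'}(\ba,\ell'\gamma),\qquad\ell=(j+l,h),\quad\ell'=(j+l',h).
\]

Fix $\pm\gamma$ modulo $q$, at a cost $q^3$. The remaining conditions are
$b_i\mid(\ell\gamma)_i$ and $b_i'\mid(\ell'\gamma)_i$. Let $g$ and $g'$ be
the greatest common divisors of the entries of $\ell$ and of $\ell'$; both
divide $h$. The solutions, if there are any, form one coset
$\gamma_0\Gamma$, where
\[
 \Gamma=\{\sigma\equiv\pm1\ (q):\ q_1\mid\sigma_{21},\ q_2\mid\sigma_{12}\},
 \qquad q_i=\Big[\frac{b_i}{(b_i,g)},\frac{b_i'}{(b_i',g')}\Big].
\]
After a smooth partition of $F_{j,k}$ into $O(1)$ pieces,
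Lemma~\ref{lem:GM} applies with $Y_1\asymp A_1$, $Y_2\asymp JA_1/|h|$,
$Y_3\asymp JA_2/|h|$ and $Z\lesssim1$. We take $X=B^4$. Both values of
$\rho$ satisfy $\rho^{\pm1}\lesssim B^2$.

The $\sigma\in\SL(\ZZ)$ with a prescribed rational eigenvector are the
matrices $\pm(1+m\mathfrak n)$, $m\in\ZZ$, for one nonzero integral
nilpotent $\mathfrak n$. They contribute $\lesssim B^2$ to
$\cK(\SL(\ZZ),\rho)$. There are $O(H^{2+o(1)})$ non-triangular $\sigma$ with
$\|\sigma\|_\rho\le H$, as one sees by choosing the diagonal first. Hence
$\cK(\SL(\ZZ),\rho)\lesssim B^4$.

Suppose that $\sigma\in\gamma_0\Gamma\gamma_0^{-1}$. Then $\ell$ and
$\ell\sigma$ both annihilate the $i$th column of $\gamma_0$ modulo $b_i$,
and this column is primitive. So $b_1$ and $b_2$ divide
$\det(\ell,\ell\sigma)$. Likewise $b_1'$ and $b_2'$ divide
$\det(\ell',\ell'\sigma)$. There are three cases.
\begin{itemize}[label=---,leftmargin=2em]
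\item If neither determinant vanishes, $\sigma$ occurs for $N^{o(1)}$
 choices of $(\bb,\bb')$.
\item If just one vanishes, $\sigma$ has a prescribed eigenvector and
 occurs for $\lesssim B^2$ choices.
\item If both vanish, $\sigma=\pm1$, and there are at most $B^4$ choices.
\end{itemize}
Therefore $\sum_{\bb,\bb'}\cK(\gamma_0\Gamma\gamma_0^{-1},\rho)\lesssim B^4$.
The same bound holds with $\Gamma$ itself, because $\sigma\in\Gamma$ forces
$b_1,b_1'\mid h\sigma_{21}$ and $b_2,b_2'\mid h\sigma_{12}$. By
Cauchy--Schwarz, the deviations sum to
\[
 \lesssim N^{1/2}(N/B^8)^{7/64}B^4\le N^{1-3\eps}.
\]
This proves \eqref{eq:dispersion}.\qed

\section{A signed sieve weight}\label{sec:signed}

\subsection{Main result}

A \emph{partition} of $\sigma>0$ is a finite multiset
$\bx=\{x_1,\dots,x_j\}$ of positive reals with sum $\sigma$. It is odd or
even according to the parity of $j$. Define a measure $m_\sigma$ on
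partitions by
\[
 \int\Phi\,dm_\sigma=\sum_{j\ge1}\frac1{j!}
 \int_{x_1+\dots+x_j=\sigma}\Phi(\bx)\,
 \frac{dx_1\cdots dx_{j-1}}{x_1\cdots x_j}.
\]
Marking one part $x<\sigma$ turns $dm_\sigma$ into $(dx/x)\,dm_{\sigma-x}$.
Put
\[
 \cM(\Phi)=8\int\Phi\,dm_8,\qquad
 \Lambda_t(\bx)=\sum_{S\subseteq\{1,\dots,j\}}(-1)^{\#S}
 \Big(t-\sum_{i\in S}x_i\Big)_+.
\]
The one-part partition, which will represent the primes, has $\cM$-mass $1$.

\begin{proposition}\label{prop:signed}
Let $t_1=1-24\eps$, $t_2=4-24\eps$ and
$\psi=\Lambda_{t_1}\Lambda_{t_2}/(t_1t_2)$. If $\eps>0$ is small enough,
then $\cM(|\psi|)<\infty$, $\cM(\psi)>1$ and
$\cM(\psi)+3\cM(\psi^-)<3$.
\end{proposition}

Parts of size at least $t$ may be deleted without changing $\Lambda_t$.
Replacing $S$ by its complement gives
\begin{equation}\label{eq:reflect}
 \Lambda_t(\bx)=(-1)^j\Lambda_{\sigma-t}(\bx)\qquad(j\ge2).
\end{equation}
In particular $\Lambda_t(\bx)=0$ if $j\ge2$ and $t\ge\sigma$. The next lemma
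is a continuous form of the classical mean square of Selberg's weights,
split by parity.

\begin{lemma}\label{lem:cov}
For $0\le s,t\le\sigma$, the integral of $\Lambda_s\Lambda_t\,dm_\sigma$
over the odd partitions, and over the even partitions, equals
\[
 \tfrac12\big(\min(s,t)\pm(s+t-\sigma)_+\big),
\]
with the sign $+$ in the odd case and $-$ in the even case.
\end{lemma}

\begin{proof}
For $g\in L^2[0,\sigma]$, let $\phi_g(\bx)=\int_0^\sigma g(t)\,d\Lambda_t(\bx)$.
We claim that the two integrals of $\phi_g\phi_{\tilde g}$ are
$\frac12\int_0^\sigma g(t)(\tilde g(t)\pm\tilde g(\sigma-t))\,dt$. The lemma
is the case of indicator functions.

Let $g=ae^{-at}$ and $\tilde g=be^{-bt}$ with $a,b>0$. Then
$\phi_g=\prod_i(1-e^{-ax_i})$. The Laplace transforms in $\sigma$ of the
two integrals are $\frac12(Z-Z^{-1})$ and $\frac12(Z+Z^{-1})-1$, where
\[
 Z=\exp\int_0^\infty(1-e^{-ax})(1-e^{-bx})e^{-ux}\frac{dx}x
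 =\frac{(u+a)(u+b)}{u(u+a+b)}.
\]
Since $Z-1=ab/(u(u+a+b))$ and $1-Z^{-1}=ab/((u+a)(u+b))$, the claim follows
for exponentials, both sides being continuous in $\sigma$. Thus
$g\mapsto\phi_g$ is an isometry into $L^2(m_\sigma)$ on their span, which is
dense. As $\phi_g(\bx)$ is continuous in $g$ for each $\bx$, the claim
extends to all $g$ and $\tilde g$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:signed}}

By Lemma~\ref{lem:cov}, $\psi$ tends to $\psi_0=\Lambda_1\Lambda_4/4$ in
$L^1(m_8)$ as $\eps\to0$, and $\cM(\psi_0)=2$. So it suffices to prove that
\begin{equation}\label{eq:goal}
 \cM(|\psi_0|)<8/3.
\end{equation}

Put $U=\Lambda_1$, $V=-\Lambda_4/2$ and $D=(|U|-|V|)^2$. Integrals over sets
of partitions of $8$ are taken with respect to $m_8$. Let $\cB$ be the set
of even partitions with all parts less than $4$. By \eqref{eq:reflect}, $V$
vanishes on every partition outside $\cB$ with at least three parts. Also by
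\eqref{eq:reflect}, if $\bx$ is even with at least four parts and $4-r$ is
one of them, then
\begin{equation}\label{eq:peel}
 V(\bx)=\Lambda_r(\bx\setminus\{4-r\}).
\end{equation}

Let $q(\sigma)$ be the integral of $\Lambda_1^2\,dm_\sigma$ over odd
partitions. It equals $\sigma$, $(3-\sigma)/2$ and $1/2$ on $(0,1]$, $[1,2]$
and $[2,\infty)$ respectively. Subtracting the even partitions with a part
exceeding $4$, we find
\begin{align*}
 \int_\cB U^2&=\frac12-\int_0^4\frac{q(\sigma)\,d\sigma}{8-\sigma}
 =1-8\log\frac87+\frac52\log\frac76-\frac12\log\frac32=0.11439\ldots,\\
 \int_\cB V^2&=\frac12-\frac14\int_0^4\frac{x\,dx}{8-x}
 =\frac32-2\log2=0.11370\ldots.
\end{align*}
The two-part partitions contribute
$2\int_0^4\min(x,1)(8-x)^{-1}dx=1.25573\ldots$ to $\cM(|\psi_0|)$. Since
$8|\psi_0|=2(U^2+V^2-D)$, we obtain
\begin{equation}\label{eq:base}
 \cM(|\psi_0|)\le2.71194-2\int_\cB D.
\end{equation}

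We bound $\int_\cB D$ from below on several disjoint sets. For $0\le v\le1$,
the partitions of $4-v$ into two parts exceeding $1$ have mass
$\log(3-v)/(4-v)$. This function of $v$ is concave, so for $0\le r\le1$,
\begin{equation}\label{eq:chord}
 H(v,r):=\frac{\log(3-v)}{(4-v)(4-r)}\ge\frac{(0.2746-0.0436v)(4+r)}{16}.
\end{equation}

\smallskip
\emph{Four parts.} Let $x_1<x_2<x_3<x_4=4-r$ with $r>0$. Then $r<x_2$ and
$x_3>1$. So $V=\min(x_1,r)$ by \eqref{eq:peel}. Also $U=\min(x_1,1)$ if
$x_2>1$, and $U=(x_1+x_2-1)_+$ otherwise.

(i) Suppose that $r<x_1<1<x_2$. With $v=x_1-r$, the contribution is the
integral of $v^2(v+r)^{-1}H(v,r)$ over $v,r>0$, $v+r<1$. The weight
$v^2/(v+r)$ has mass $1/9$, and under it $v$, $r$ and $vr$ have means
$9/16$, $3/16$ and $9/100$. By \eqref{eq:chord} we get at least $0.00727$.

(ii) Suppose that $r<1<x_1$. The contribution is
\[
 \int_0^1\frac{(1-r)^2}{16-r^2}\int_2^{3+r}\frac{\log(t-1)}t\,dt\,dr
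 \ge\int_0^1\frac{(1-r)^2(0.1472+0.231r)}{16}\,dr>0.00426.
\]

(iii) Suppose that $V>1$, so that $U=1$. The condition $V>2-s$ says that all
parts lie within $s$ of $2$. This is an octahedron of volume $16s^3/3$, on
which $(4-s^2)^2\le\prod x_i\le16$. So, among four-part partitions,
\begin{equation}\label{eq:oct}
 \frac{s^3}{72}\le m_8(V>2-s)\le\frac{2s^3}{9(4-s^2)^2}.
\end{equation}
The contribution is at least $\int_0^12(1-s)s^3\,ds/72=1/720>0.00138$.

(iv) Suppose that $x_2<1<x_1+x_2$. Put $u=x_1+x_2-1$ and $w=1-x_2$. Here
$x_3x_4\le49/4$. Integrating over $0<r<(x_1+x_2)/2$ gives at least
\[
 \frac4{49}\iint_{\substack{u,w>0\\u+2w<1}}
 \frac{\frac13(u^3+w^3)+\frac12w^2(1-u-2w)}{(u+w)(1-w)}\,du\,dw
 =\frac4{49}\cdot\frac{3\log2-1}{54}>0.00163.
\]

\smallskip
\emph{Partitions with $U=0$.} Suppose that the parts below $1$ form a
partition $\by$ with at least two parts and sum $s<1$. Then $U=0$ and
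$D=V^2$. We integrate over $\by$ by Lemma~\ref{lem:cov}.

(v) Suppose that there are two other parts, the larger being $4-r$ with
$0<r<s/2$. Then $V=\Lambda_r(\by)$, whose square has integral $r/2$. The
contribution is at least
\[
 \int_0^1\frac{s^2\,ds}{4(8-s)^2}>0.00158.
\]

(vi) Suppose that there are three other parts, the largest being $4-r$ with
$0<r<s$. Put $v=s-r$ and $t=\min(r,v)$. Again $V=\Lambda_r(\by)$, and now
$\by$ is odd with at least three parts. The contribution is the integral of
$(t/2-t^2/s)H(v,r)$ over $0<r<s<1$. The weight $t/2-t^2/s$ has mass $1/72$.
Under it $v$ and $r$ have mean $3/8$, and $vr$ has mean at most $3/20$. By
\eqref{eq:chord} we get at least $0.00098$.

(vii) Suppose that there are four other parts. Put $T=s/2$, and write them
as $(4-T\pm\alpha_1\pm\alpha_2\pm\alpha_3)/2$ with an even number of minus
signs. Their measure is at least
$d\alpha_1\,d\alpha_2\,d\alpha_3/(3(4-T)^4)$. Keep only the octahedron
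$\sum|\alpha_i|<\rho:=2-T$. On it, only pairs of these four parts
contribute to $\Lambda_4$, and $V=-\sum_i\Lambda_{T-|\alpha_i|}(\by)$. The
integral of $V^2$ over $\by$ is therefore
$\frac12\int_0^T\#\{i:|\alpha_i|<t\}^2\,dt$. Integrating this over the
octahedron gives
\[
 \frac12\int_0^T(12\rho^2t+36\rho t^2-44t^3)\,dt=12T^2-\tfrac{17}2T^4.
\]
This weight on $[0,\frac12]$ has mass $0.446875$, and under it $T$ has mean
exceeding $0.37$. By Jensen's inequality, the integral of $V^2$ over the set
(vii) is at least
\[
 \tfrac23\cdot0.446875\cdot3.63^{-4}>0.00171.
\]

\smallskip
\emph{Partitions with no large part.} Let $\cC$ be the set of even
partitions with all parts below $8/3$. At most two parts can exceed $8/3$.
So inclusion--exclusion, \eqref{eq:peel} and Lemma~\ref{lem:cov} give
\begin{align*}
 \int_\cC V^2&=\int_\cB V^2
 -\int_0^{4/3}\Big(\frac r2-\frac{r^2}{4+r}\Big)\frac{dr}{4-r}
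 +\frac14\iint_{[0,4/3]^2}\frac{\min(r,r')\,dr\,dr'}{(4-r)(4-r')}\\
 &=\frac56-2\log\frac32+\frac23\int_1^{3/2}\log^2t\,dt>0.04254,\\
 \int_\cC U^2&=\frac12-\int_0^{16/3}\frac{q(\sigma)\,d\sigma}{8-\sigma}
 +\frac{\log2}8
 +\int_1^{8/3}\frac{\min(s-1,1)\log(2-3s/8)}{2(8-s)}\,ds<0.01743.
\end{align*}
The last two integrals are $0.58833\ldots$ and less than $0.01912$. The
second of them, like the constant $0.1472$ in (ii), is evaluated by
\[
 \int_2^v\frac{\log(t-1)}t\,dt
 =\frac12\log^2v+\sum_{n\ge1}\frac1{n^2v^n}-\frac{\pi^2}{12}.
\]

Put $E=\frac7{16}V^2-\frac79U^2$, so that $D\ge E$ everywhere. We remove
the four-part partitions from $\int_\cC E$. If such a partition has
$x_1=x<4/3$, then $V=x$, $U=\min(x,1)$ and $E\le0$. The other three parts
range over a triangle of area $x^2/2$, so $x$ has density at least
$9x/(4(8-x)^3)$. These partitions contribute at most
\[
 -\int_0^{4/3}\Big(\frac79\min(x,1)^2-\frac7{16}x^2\Big)
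 \frac{9x\,dx}{4(8-x)^3}
 \le-\frac{49}{256\cdot7.2^3}-\frac1{2304}<-0.000946.
\]
If $x_1>4/3$, then $V>4/3$ and $U=1$. By \eqref{eq:oct}, these partitions
contribute at most
\[
 \frac7{36}\int_0^{2/3}\frac{s^3\,ds}{(2-s)(2+s)^2}\le\frac7{5832}<0.001201.
\]
Hence, if $\cC'$ is the subset of $\cC$ with at least six parts,
\[
 \int_{\cC'}E>\tfrac7{16}\cdot0.04254-\tfrac79\cdot0.01743-0.00026>0.00479.
\]

The sets (i)--(vii) are pairwise disjoint, and only (vii) meets $\cC'$. On
(vii), both $D$ and $D-E$ are at least $\frac9{16}V^2$. Therefore
\[
 10^5\int_\cB D>727+426+138+163+158+98+96+479=2285.
\]
Now \eqref{eq:base} gives $\cM(|\psi_0|)<2.6663$, which proves
\eqref{eq:goal}.\qed

\section{A modification of Maynard--Tao}\label{sec:MT}

\subsection{Main result}

\begin{proposition}\label{prop:MT}
There is an absolute $c_0>0$ such that, for every sufficiently small
$\eta>0$, there are $K$ and $c>0$ for which the following holds when $N$ is
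large. Let $\cH\subseteq[1,y]$ be admissible and partitioned into sets
$\cH_1,\cH_2,\cH_3$ of size $K$. Then there is a random integer
$n\in I=(N,N+N^{1-\eta}]$, taking each value with probability
$O(N^{7\eta-1})$, such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item for each $i$, the set $n+\cH_i$ contains a prime with probability at
 least $1/3+c_0$;
\item with probability $1-o(1)$, every prime in $n+[1,y]$ lies in $n+\cH$.
\end{enumerate}
\end{proposition}

Fix $\eps$ and $\psi$ as in Proposition~\ref{prop:signed}, and $\delta$ as
in Proposition~\ref{prop:corr}. We then choose, in this order, $\kappa$
small, $\eta$ small, $K$ large and $c$ small. Put $k=3K$ and $Q=N^{3\eta}$.
Write $\Av$ for the average over $n\in I$.

We use Gallagher's theorem \cite[Theorem 7]{Gal} in the following form.
There are absolute $c_1,c_2>0$ such that
\begin{equation}\label{eq:gal}
 \sum_{q\le Q}\ \sideset{}{^*}\sum_{\chi\bmod q}
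 \Big|\sum_{X<p\le X+Y}\chi(p)\log p-\ind{q=1}Y\Big|
 \ll Y\exp\Big(-c_1\frac{\log X}{\log Q}\Big)
\end{equation}
whenever $X/Q\le Y\le X$ and $\exp(\sqrt{\log X})\le Q\le X^{c_2}$. The sum
is over primitive characters, omitting at most one real character, which
depends only on $Q$ and whose conductor tends to infinity with $Q$. Let
$p_0$ be the largest prime factor of that conductor. If no character is
omitted, let $p_0$ be any prime in $(L,2L]$. In both cases $p_0\le Q$ and
$p_0\to\infty$.

\subsection{The weight}

Let $w_0$ be given by Proposition~\ref{prop:cover}, and put
$\varpi=P/(\varphi(P)L)$. Let $r$ run over squarefree integers coprime to
$p_0P$. For fixed $t>0$ we have the standard estimate
\begin{equation}\label{eq:harmonic}
 \sum_{r\le N^t}1/\varphi(r)\sim t/\varpi.
\end{equation}
The functions $e_r(n)=\prod_{p\mid r}(1-p\ind{p\mid n})/(p-1)$ are
orthogonal, and $\EE e_r^2=1/\varphi(r)$.

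As in \cite{May}, we use a truncated product. Let
$g(t)=(t+k^{-1}(\log k)^{-3/2})^{-1}$ on $[0,\eta/4]$, and $g=0$ elsewhere.
Put $g_j=\int g^j$ and $\varrho=g_1^2/g_2$. As $k\to\infty$ we have
$g_1\sim\log k$ and $g_2\sim k(\log k)^{3/2}$. So we may choose $K$ with
\begin{equation}\label{eq:K}
 kg_1/g_2\le\eta^2,\qquad K\varrho\ge1/\eta.
\end{equation}
Define
\[
 M(n)=\sum_{\prod_hr_h\le N^\eta}\ \prod_{h\in\cH}
 g\Big(\frac{\log r_h}L\Big)e_{r_h}(n+h),\qquad
 w=(\varpi/g_2)^kw_0M^2.
\]
For $\cJ\subseteq\cH$, define $M_\cJ$ and $w_\cJ$ by replacing $e_r(n+h)$
with $1/\varphi(r)$ for each $h\in\cJ$. Every $w_\cJ$ is nonnegative and has
level $Q$. Also $w_\cJ(n)=w(n)$ if no $n+h$ with $h\in\cJ$ has a prime
factor up to $N^\eta$.

\begin{lemma}\label{lem:weight}
If $j=\#\cJ\le2$, then $\EE w_\cJ=(1+O(\eta))(\varrho/\varpi)^j$. For
$h\in\cJ$, let $\xi_h(n)=\sum_{d\mid n}\beta_{h,d}$, where $d\le N$,
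$(d,p_0P)=1$ and $\beta_{h,d}=O(1)$. Then
\[
 \EE\Big(w_\cJ\prod_{h\in\cJ}\xi_h(n+h)\Big)
 =\EE w_\cJ\prod_{h\in\cJ}\EE\xi_h+O(L^{O(1)}/z).
\]
\end{lemma}

\begin{proof}
The factor $w_0$ is independent of the others. Expand these in divisibility
conditions $d_h\mid n+h$. The coefficients are at most $L^{O(1)}$ times
divisor functions. A prime exceeding $z$ divides at most one $n+h$. So we
may treat the numbers $n+h$ as independent, with an error
$L^{O(1)}\sum_{p>z}p^{-2}$. This proves the second assertion.

By orthogonality and \eqref{eq:harmonic}, $\varpi^{k+j}\EE M_\cJ^2$ tends to
\[
 \int\Big(\int\ind{t_1+\dots+t_k\le\eta}\prod_ig(t_i)\,dt_1\cdots dt_j\Big)^2
 dt_{j+1}\cdots dt_k.
\]
Without the indicator this is $g_1^{2j}g_2^{k-j}$. The indicator matters
only when $t_{j+1}+\dots+t_k>\eta/2$. As $\int tg^2\le g_1$, Markov's
inequality bounds the relative loss by $2kg_1/(\eta g_2)\le2\eta$.
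\end{proof}

\subsection{Mean and variance}

Call $n$ \emph{rough} if all its prime factors exceed $N^\kappa$. Its
\emph{type} is the partition of $8$ with parts $8\log p/\log n$, where $p$
runs over the prime factors with multiplicity. For a function $\Phi$ on
partitions, let $\Phi(n)$ be its value at the type of $n$ if $n$ is rough,
and $0$ otherwise. Let $\cM_\kappa$ be $\cM$ restricted to partitions with
all parts at least $8\kappa$. Only $O(N^{1-\kappa})$ rough numbers up to
$3N$ fail to be squarefree. They may be ignored, because $w\ll Q^2$ and
$\eta$ is small in terms of $\kappa$.

\begin{lemma}\label{lem:mean}
Let $\Phi$ be $\psi$, $\psi^-$, $\psi^2$ or the indicator of the one-part
partition. For $h\in\cH$,
\[
 \Av\,w\,\Phi(n+h)=\varrho\,(\cM_\kappa(\Phi)+O_\kappa(\eta)).
\]
For $h\in[1,y]\setminus\cH$, the left side is $O(1/z)$.
\end{lemma}

\begin{proof}
Let $\EE_hw$ be the mean of $w$ over those $n$ for which $n+h$ has no prime
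factor up to $Q$. Write $n+h=mp$, with weight $\log p/\log(mp)$. Fix a
rough $m$, and regard $p\mapsto w(mp-h)$ as a function on reduced residue
classes. It is a combination of characters whose conductors are at most $Q$
and coprime to $p_0$. The principal character has coefficient $\EE_hw$, and
since $w\ge0$ no coefficient is larger in modulus. The type of $mp$ varies
by $o(1)$ as $p$ varies. So \eqref{eq:gal} applies, with relative error
$O_\kappa(\eta)$.

Now sum over $m$ by Mertens' theorem. The $m$ within a bounded factor of
$N^{1-\kappa}$ are negligible. Symmetrizing in the parts, we obtain
\[
 \Av\,w\,\Phi(n+h)=L^{-1}(\cM_\kappa(\Phi)+O_\kappa(\eta))\,\EE_hw.
\]
If $h\in\cH$, then $\EE_hw_0\sim P/\varphi(P)$ by
Proposition~\ref{prop:cover}, and $\EE_hM^2\sim\EE M_{\{h\}}^2$ as in
Lemma~\ref{lem:weight}. So $\EE_hw=(1+O(\eta))\varrho L$. If $h\notin\cH$,
then $\EE_hw_0\le Lz^{-10}$ and $\EE_hM^2\le L^{O(1)}$.
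\end{proof}

\begin{lemma}\label{lem:var}
Let $\Psi_i(n)=(K\varrho)^{-1}\sum_{h\in\cH_i}\psi(n+h)$. Then, with an
absolute implied constant,
\[
 \Av\,w\,(\Psi_i-\cM_\kappa(\psi))^2\ll\kappa.
\]
\end{lemma}

\begin{proof}
Put $x_d=8\log d/L$ and $F_i(t)=(1-|t|/t_i)_+$. With $a$ and $b$ rough, let
\[
 \xi(n)=\sum_{ab\mid n}\mu(a)\mu(b)F_1(x_b)\sum_{d\mid b}\mu(d)F_2(x_a+x_d).
\]
For squarefree rough $n\in[N,3N]$ we have $\psi(n)=\xi(n)+o(1)$. For all
$1\le n\le3N$ we have $|\xi(n)|\le e^{O(1/\kappa)}$, and $\EE\xi$ obeys the
same bound.

Let $\nu^\pm$ be $\ind{p_0\nmid n}$ times the upper and lower sieves of the
fundamental lemma \cite[Theorem 19.1]{Kou} for the primes $p\ne p_0$ in
$(z,N^\kappa]$, with divisors up to $N^\eps$. Their coefficients are bounded
by $1$, and
\[
 \EE\nu^+\ll\varpi/\kappa,\qquad
 \EE(\nu^+-\nu^-)\ll u^{-u/2}\varpi/\kappa,\qquad u=\eps/\kappa.
\]
Moreover
\[
 0\le\nu^+(n)-\ind{n\text{ rough}}
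 \le\nu^+(n)-\nu^-(n)+\sum_{p\mid P}\ind{p\mid n}.
\]

The Fourier transform of $F_2$ is integrable, so Fourier inversion
separates $x_a$ from $x_d$. Hence $\xi\nu^+$ is an integral, of bounded
total mass, of functions \eqref{eq:bilinear}; the divisors from $\nu^+$ are
absorbed into $b$. Expand $w_\cJ$ into residue classes, at a cost
$N^{O(\eta)}$. Proposition~\ref{prop:corr} then replaces $\Av$ by $\EE$,
with a power saving, in any average of $w_\cJ$ times at most two factors
$\xi\nu^+$, $\nu^\pm$ or $\sum_{p\mid P}\ind{p\mid\cdot}$, taken at distinct
shifts.

Let $j=\#\cJ\in\{1,2\}$. In $\Av\,w\prod_{h\in\cJ}\psi(n+h)$ we may replace
$w$ by $w_\cJ$. We then replace $\psi$ by $\xi\nu^+$, and estimate the error
by the inequality above and Lemma~\ref{lem:weight}. The conditions at $p_0$
contribute factors $1+o(1)$. The sum over $p\mid P$ is negligible, since it
is at most $z$ and, at $n+h$, vanishes for $n\notin\mathcal E$. The
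remaining error is
\[
 \ll e^{O(1/\kappa)}(u^{-u/2}+o(1))\varrho^j\ll\kappa\varrho^j,
\]
as $\kappa$ is small. Put $\vartheta=\EE(\xi\nu^+)/\varpi$, which is
$O_\kappa(1)$. Lemma~\ref{lem:weight} now gives
\[
 \Av\,w\prod_{h\in\cJ}\psi(n+h)=\varrho^j(\vartheta^j+O(\kappa)).
\]

Comparing the case $j=1$ with Lemma~\ref{lem:mean}, we see that
$\vartheta=\cM_\kappa(\psi)+O(\kappa)$. The diagonal terms of
$\Av\,w\Psi_i^2$ are $O_\kappa(1/(K\varrho))=O(\kappa)$, by
Lemma~\ref{lem:mean} and \eqref{eq:K}. Also $\Av w=1+O(\eta)$. Expanding the
square completes the proof.
\end{proof}

\begin{proof}[Deduction of Proposition \ref{prop:MT}]
Choose $n\in I$ with probability proportional to $w(n)\ll N^{6\eta}$. Part
(ii) follows from Lemma~\ref{lem:mean}.

Let $X_i$ be the number of primes in $n+\cH_i$. The function $\psi+\psi^-$
is nonnegative and equals $1$ at the primes in question. Hence
\[
 \frac{X_i}{K\varrho}\le\ind{X_i>0}\Psi_i
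 +\frac1{K\varrho}\sum_{h\in\cH_i}\psi^-(n+h).
\]
Take expectations, and apply Lemmas \ref{lem:mean} and \ref{lem:var} with
Cauchy--Schwarz. This gives
\[
 1\le\cM_\kappa(\psi)\,\mathbb P(X_i>0)+\cM_\kappa(\psi^-)+O(\sqrt\kappa).
\]
As $\kappa\to0$, the two masses tend to $\cM(\psi)$ and $\cM(\psi^-)$. Part
(i) now follows from Proposition~\ref{prop:signed}.
\end{proof}

\section{Main theorem and deduction of Theorems \ref{thm:limit} and
\ref{thm:finite}}\label{sec:main}

\begin{theorem}\label{thm:general}
For every sufficiently small $\eta>0$ there are $K$ and $c>0$ such that the
following holds for all large $N$. Let $y=cR_*(N)$, and let
$\cH\subseteq[1,y]$ be an admissible set partitioned into three sets
$\cH_1,\cH_2,\cH_3$ of size $K$. Then there are at least $N^{1-8\eta}$
integers $n\in(N,N+N^{1-\eta}]$ for which $n+h$ and $n+h'$ are consecutive
primes, for some $h$ and $h'$ in different sets $\cH_i$.
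\end{theorem}

\begin{proof}
In Proposition~\ref{prop:MT}, the expected number of sets $n+\cH_i$
containing a prime is at least $1+3c_0$. So with probability at least $c_0$,
two of them contain primes and $n+[1,y]$ has no prime outside $n+\cH$. Some
two consecutive primes then lie in different sets. Each value of $n$ has
probability $O(N^{7\eta-1})$, and the count follows.
\end{proof}

From now on $\eta$ is fixed, and we decrease $c$ as necessary.

\begin{proof}[Deduction of Theorem \ref{thm:finite}]
Let $D=\prod_{p\le3K}p$. Choose disjoint sets of $K$ multiples of $D$ from
the three intervals $(u,u+3KD]$, where $u=0,s,s+t$. Their union is
admissible. Theorem~\ref{thm:general} gives the result with $C=3KD$.
\end{proof}

\begin{proof}[Deduction of Theorem \ref{thm:limit}]
There are arbitrarily large $N$ with $f(N+N^{1-c})-f(N)\le1/\log N$, since
otherwise $f$ would grow at least like a power. For these $N$, apply
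Theorem~\ref{thm:finite} with $s=(\alpha_2-\alpha_1)f(N)$ and
$t=(\alpha_3-\alpha_2)f(N)$. One pair $i<j$ occurs infinitely often, which
proves the first assertion.

Thus the open set $\cN=(0,\infty)\setminus\cL[f]$ is disjoint from
$\cN+\cN$. If $\beta\in\cN$, then $\cN$ is disjoint from $\beta-\cN$, so
$\lambda(\cN\cap[0,\beta])\le\beta/2$. Letting $\beta$ approach the supremum
of $\cN\cap[0,X]$ gives \eqref{eq:half}.

For \eqref{eq:twothirds} we use Raikov's theorem \cite{Rai}. It says that
if two subsets of $[0,\infty)$ contain $0$, have measure at least $at$ and
$bt$ in $[0,t]$ for all $t\le T$, and $a+b\le1$, then their sum has measure
at least $(a+b)T$ in $[0,T]$. Let
\[
 \Delta=\lim_{Y\to\infty}\sup_u\lambda(\cN\cap[u,u+Y])/Y.
\]
We may assume that $\Delta>0$. Then $\Delta\le1/2$, since $\cN$ is disjoint
from one of its translates. Fix $\zeta\in(0,\Delta)$, and fix $Y$ for which
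the supremum is at most $\Delta+\zeta$. There is a $v$ with
\[
 \lambda(\cN\cap[v,v+t])\ge(\Delta-\zeta)t\qquad(0\le t\le Y).
\]
To find it, minimize $\lambda(\cN\cap[0,v])-(\Delta-\zeta)v$ over a very
long interval on which $\cN$ has density above $\Delta-\zeta/2$. Put
$B=\cN\cap[v,v+Y]$.

Let $A\subseteq\cN\cap[0,X]$ be a finite union of closed intervals of
positive length. Starting from $u=\min A$, take the least $T>0$ for which
$A$ has density $\Delta+\zeta$ in $[u,u+T]$. Then $T\le Y$, and by Raikov's
theorem $A+B$ has measure at least $2\Delta T$ in $[u+v,u+v+T]$. Repeat from
the next component of $A$. This gives
\[
 \lambda(A+B)\ge\frac{2\Delta}{\Delta+\zeta}\,\lambda(A).
\]
But $A$ and $A+B$ are disjoint subsets of $[0,X+v+Y]$. Let $A$ exhaust
$\cN\cap[0,X]$, then let $X\to\infty$ and $\zeta\to0$. We find that $\cN$
has upper density at most $1/3$.
\end{proof}

Finally, Theorem~\ref{thm:general} carries information about exact values
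of gaps. Let $\mathfrak S(h)$ be the Hardy--Littlewood singular series for
prime pairs with difference $h$, which vanishes for odd $h$.

\begin{theorem}\label{thm:exact}
There is an absolute $c>0$ with the following property. Let $\mathcal D$ be
the set of differences of consecutive primes in $[N,N+N^{1-c}]$. If
$Y\le cR_*(N)$ and $Y\to\infty$, then
\[
 \sum_{h\le Y,\ h\in\mathcal D}(Y-h)\mathfrak S(h)
 \ge\Big(\frac12-o(1)\Big)\sum_{h\le Y}(Y-h)\mathfrak S(h).
\]
\end{theorem}

\begin{proof}
Fix $v\ge3K$ and put $D=\prod_{p\le v}p$. Form a graph on the integers in
$[1,Y]$ coprime to $D$, joining two of them when their difference is not in
$\mathcal D$. Any $3K$ vertices form an admissible set. So, by
Theorem~\ref{thm:general}, the graph contains no complete tripartite graph
with parts of size $K$. By the Erd\H os--Stone theorem \cite{ES}, its edge
density is at most $1/2+o(1)$.

The number of pairs of vertices with difference $h$ is
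$(Y-h)(\varphi(D)/D)^2\mathfrak S_v(h)+O_v(1)$, where $\mathfrak S_v$ is the
Euler product for $\mathfrak S$ truncated at $v$. The mean of
$|\mathfrak S-\mathfrak S_v|$ tends to $0$ as $v\to\infty$, and the theorem
follows.
\end{proof}

\end{document}
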